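# Hirzebruch's inequality holds for pseudolines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hirzebruch's inequality $t_2+\frac34t_3\ge n+\sum_{k\ge5}(2k-9)t_k$ for every arrangement of $n$ pseudolines with at most $n-3$ through a point. We also raise the constant in the weak Dirac theorem for pseudolines from $1/845$ to $5/16$. Both results follow from a new trigonometric inequality, in which equality holds exactly for reflection arrangements. We obtain it by continuing the magnitude of the tope graph along the unit circle and determining the sign of its residue at $q=e^{i\pi/n}$.

## 1. Introduction

Throughout, $\mathcal A$ is an arrangement of $n\ge3$ pseudolines in $\mathbb{RP}^2$, not all through one point. Let $t_k$ be the number of vertices on exactly $k$ pseudolines, let $M$ be the largest multiplicity of a vertex, and put $I=\sum_k kt_k$.

### Previous results

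For straight lines, real or complex, with $M\le n-3$, Hirzebruch [Hi] proved
$$t_2+\tfrac34t_3\ \ge\ n+\sum_{k\ge5}(2k-9)t_k. \tag{H}$$
Langer [La] proved $I\ge n^2/3+n$ when $M\le 2n/3$. An equivalent form is known as Bojanowski's inequality. Han [Ha] deduced that some line has at least $n/3+1$ vertices. The original proofs use Bogomolov–Miyaoka–Yau inequalities. Erdős and Purdy, and later Brass, Moser and Pach [BMP, p. 315, Problem 7], asked for an elementary proof of (H); see the survey [Po]. Simpler proofs for straight lines have recently been found [dBP2, dB], but they rely on coordinates.

For pseudolines, (H) has remained open, as Dumitrescu [Du] points out. De Borbon and Panov [dBP1, Conjecture 7.42] conjecture that a weighted form of Langer's inequality holds for pseudolines, and they relate this to the symplectic Bogomolov–Miyaoka–Yau conjecture. The known substitutes are Melchior's inequality $t_2\ge3+\sum_{k\ge4}(k-3)t_k$ and Shnurnikov's inequality [Sh]
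$$t_2+\tfrac32t_3\ge 8+\sum_{k\ge4}\left(2k-\tfrac{15}2\right)t_k\qquad(M\le n-3).$$

Goodman and Pollack conjectured that some pseudoline always has at least $cn$ vertices. The best previous constant is Dumitrescu's $c=1/845$, for large $n$ [Du]. Examples of Lund, Purdy and Smith [LPS] show that $c\le4/9$.

### New results

**Theorem 1.** Inequality (H) holds for every pseudoline arrangement with $M\le n-3$.

Equality holds for the reflection arrangements $A_3$ and $B_3$. The main tool is the following inequality.

**Theorem 2.** Put $\theta=\pi/(2n)$. Every $\mathcal A$ satisfies
$$\sum_{k\ge2}t_k\left(1-\frac{k\tan\theta}{\tan k\theta}\right)\ \ge\ 1 .$$
Equality holds if and only if $\mathcal A$ is isomorphic to the arrangement of a finite real reflection group of rank three, possibly reducible.

**Theorem 3.**

1. If $M\le 2n/3$, then $I\ge\frac5{16}n^2+n$.
2. Every $\mathcal A$ has a pseudoline with at least $\frac5{16}n+1$ vertices.
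3. If $M=o(n)$, then $\mathcal A$ has at least $(12/\pi^2-1-o(1))n^2$ regions, and $I\ge(18/\pi^2-3/2-o(1))n^2$. The last constant is $0.3237\ldots$

We do not reach Langer's constant $1/3$, so the de Borbon–Panov conjecture remains open.

### Method

The magnitude of a graph is the sum of the entries of the inverse of the matrix $(q^{d(B,C)})$. Koizumi [Ko], extending work with Liu [KL], computes it for the tope graph of any oriented matroid by a signed sum over faces. The answer is a specialization of the motivic zeta function and depends only on the underlying matroid. He then uses positive definiteness for real $|q|<1$ to obtain inequalities for orientable matroids.

We apply this idea on the circle $|q|=1$. There, up to a scalar, the even part of the matrix has exactly one positive eigenvalue until $q$ reaches $e^{i\pi/n}$. This fixes the sign of the residue at that point, and Theorem 2 expresses that sign.

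## 2. Proof of Theorem 2

### Chambers and gates

Lift $\mathcal A$ to a centrally symmetric arrangement of $n$ pseudocircles on $S^2$. Each chamber $C$ has a sign vector $(C_e)\in\{\pm1\}^n$, and the regions of $\mathcal A$ are the pairs $\pm C$. Let $d(B,C)$ be the number of pseudocircles separating $B$ from $C$.

For a cell $F$ (a chamber, edge or vertex), let $z(F)$ be the number of pseudocircles containing it. Let $T_F$ be the set of chambers whose closure contains $F$. Let $\iota_F$ be the involution of $T_F$ that reverses the signs of the pseudocircles containing $F$.

We use these standard facts [BLSWZ, Chapters 4–6].

- Each chamber is a polygon with at least three sides, which lie on distinct pseudocircles.
- If $B\ne C$, some side of $C$ lies on a pseudocircle separating $B$ from $C$. Call such a side *visible from $B$*.
- For each chamber $B$, a unique chamber $F\circ B\in T_F$ agrees with $B$ on the pseudocircles containing $F$. It satisfies
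$$d(B,C)=d(B,F\circ B)+d(F\circ B,C)\qquad(C\in T_F). \tag{1}$$

**Lemma 4.** If $B\ne\pm C$, the sides of $C$ visible from $B$ form a nonempty proper set of consecutive sides.

*Proof.* The set is nonempty because $B\ne C$, and proper because $-B\neq C$. If its sides are not consecutive, there are four sides in cyclic order that are alternately visible and invisible.

Delete all other pseudocircles. Then $C$ lies in a quadrilateral with these sides in the same cyclic order. The four pseudocircles can therefore be identified with the planes $x_1=\pm x_3$, $x_2=\pm x_3$, with $C$ inside $\{|x_1|,|x_2|<x_3\}$. Up to symmetry, $B$ then satisfies $x_1>x_3$, $x_1<-x_3$ and $|x_2|<x_3$. This is impossible. ∎

### The face decomposition

Let $0<y\le\theta$ and $q=e^{2iy}$. Put $K=(q^{d(B,C)})$, and let $K_F$ be its principal submatrix on $T_F$.

Each $K_F$ is invertible. For a chamber it is $(1)$, and for an edge its eigenvalues are $1\pm q$. For a vertex of multiplicity $m$, the set $T_F$ is a $2m$-cycle, and the eigenvalues are
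$$\frac{(1-q^2)(1-\omega^mq^m)}{(1-q\omega)(1-q\omega^{-1})},\qquad \omega^{2m}=1. \tag{2}$$
These are defined and nonzero, because $m<n$ gives $q^{2m}\neq1$. Define
$$A=\sum_F(-1)^{\operatorname{codim}F}\,q^{z(F)}\,K_F^{-1}\iota_F ,$$
where each term is extended by zero outside $T_F\times T_F$.

The next lemma is an operator form of the face decomposition in [Ko, §3]. Related identities appear in the treatment of Varchenko's determinant in [AM].

**Lemma 5.** For every function $g$ on chambers, $(KAg)(B)=g(B)+q^ng(-B)$.

*Proof.* By (1),
$$(KAg)(B)=\sum_F(-1)^{\operatorname{codim}F}q^{z(F)+d(B,F\circ B)}\,g\big(\iota_F(F\circ B)\big).$$
If $C=\iota_F(F\circ B)$, the exponent of $q$ is $d(B,C)$.

A given $C$ arises from exactly those of its faces $F$ for which every pseudocircle containing $F$ separates $B$ from $C$. These faces are $C$ itself, its visible sides, and its vertices between two visible sides. Their signed count is $1$ if $C=\pm B$. By Lemma 4 it is $0$ otherwise. ∎

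Both $K$ and $A$ preserve the even functions, those with $g(-C)=g(C)$. Identify these with functions on the regions of $\mathcal A$, and let $A_y$ be the restriction of $A$. The restriction of $K$ is $e^{iny}L_y$, where
$$L_y(\pm B,\pm C)=2\cos\Big(y\sum_eB_eC_e\Big).$$
Lemma 5 becomes
$$L_yA_y=2\cos(ny)\,\mathrm{Id}. \tag{3}$$
Thus $L_y$ is invertible for $0<y<\theta$. Since $A_y$ is continuous on $(0,\theta]$, it is real and symmetric on that whole interval.

### The signature

**Lemma 6.** For $0<y<\theta$, the matrix $L_y$ has exactly one positive eigenvalue.

*Proof.* By continuity and invertibility, it suffices to treat small $y$. There is a positive eigenvalue because $\mathbf 1^{\mathsf T}L_y\mathbf 1>0$.

For a real function $\mu$ on regions with $\sum\mu=0$,
$$\mu^{\mathsf T}L_y\mu=-y^2\sum_{e,e'}\Big(\sum_{\pm C}\mu(C)C_eC_{e'}\Big)^2+O(y^4)\|\mu\|^2 .$$
It remains to show that the inner sums all vanish only when $\mu=0$.

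Let the sides of $B$ lie on $e_1,\dots,e_j$ in cyclic order. By Lemma 4, the function
$$C\longmapsto 1-\frac14\sum_{i\in\mathbb Z/j}\big(1-B_{e_i}B_{e_{i+1}}C_{e_i}C_{e_{i+1}}\big)$$
is the indicator of $\pm B$. If all the inner sums vanish, pairing this function with $\mu$ gives $\mu(B)=0$. Hence $L_y$ is negative definite on a hyperplane for small $y$. ∎

**Lemma 7.** $A_\theta$ is negative semidefinite.

*Proof.* Let $0<y<\theta$. All entries of $L_y$ are positive, so Lemma 6 gives the reverse Cauchy–Schwarz inequality
$$(\mathbf 1^{\mathsf T}L_yw)^2\ge(\mathbf 1^{\mathsf T}L_y\mathbf 1)(w^{\mathsf T}L_yw).$$
Take $w=L_y^{-1}g$ with $g$ real. By (3),
$$g^{\mathsf T}A_yg\le 2\cos(ny)\,\frac{(\mathbf 1^{\mathsf T}g)^2}{\mathbf 1^{\mathsf T}L_y\mathbf 1}.$$
Let $y\to\theta$. The entries of $L_\theta$ are $2\sin(\pi d(B,C)/n)$, so the denominator has a positive limit, while $\cos(ny)\to0$. ∎

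### Conclusion

Put $y=\theta$ and $\tau(m)=\tan\theta/\tan m\theta$. Let $C$ be a $j$-gon whose vertices have multiplicities $m_1,\dots,m_j$. By (2) with $\omega=1$,
$$(A_\theta\mathbf 1)(C)=1-\frac{jq}{1+q}+\sum_{i}\frac{(1-q)\,q^{m_i}}{(1+q)(1-q^{m_i})}
=1-\frac j2+\frac12\sum_i\tau(m_i). \tag{4}$$
Sum over the regions. Each edge is a side of two regions, and a $k$-fold vertex is a corner of $2k$ regions. Euler's formula for $\mathbb{RP}^2$ gives
$$\mathbf 1^{\mathsf T}A_\theta\mathbf 1=1-\sum_kt_k\big(1-k\tau(k)\big).$$
Lemma 7 now proves the inequality.

By semidefiniteness, equality holds exactly when $A_\theta\mathbf 1=0$. Suppose this holds. Since $\tau(m)<1/m\le1/2$, formula (4) forces $j=3$ and $\sum_i1/m_i>1$ for every chamber. Since $\tau$ is strictly decreasing, two triangles sharing a side have the same multiplicity at their third vertices.

Give each chamber the metric of the spherical triangle with angles $\pi/m_i$. Adjacent triangles are mirror images, and every vertex has total angle $2\pi$. We obtain the round sphere tiled by the chambers of a reflection group.

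Conversely, for a reflection arrangement, transitivity on chambers gives $L_\theta\mathbf 1=c\mathbf 1$ with $c>0$. Since $A_\theta L_\theta=0$ by (3), we get $A_\theta\mathbf 1=0$. ∎

## 3. Linear relations among the $t_k$

Let $V$ and $f$ be the numbers of vertices and regions of $\mathcal A$. The number of edges is $I$. Put
$$u=2I-3f,\qquad D=n(n+3)-3I,\qquad S=\sum_{k\ge5}(k-6)^2t_k .$$
Here $u\ge0$, since each $j$-gonal region contributes $j-3$ to it. Euler's formula and counting pairs of pseudolines give
$$f=1+\sum_k(k-1)t_k,\qquad 3V=I+3+u,\qquad\sum_kk(k-1)t_k=n(n-1). \tag{5}$$
It follows that
$$4\Big(t_2+\tfrac34t_3-n-\sum_{k\ge5}(2k-9)t_k\Big)=S-D .$$
So **(H) is equivalent to $D\le S$**, while Langer's inequality is $D\le0$. The same identities give
$$3\sum_k(k-2)(k-3)t_k=(n-3)(n-6)+2D+6u, \tag{6}$$
$$D\equiv n(n+3)+3u\pmod 9. \tag{7}$$

The next lemma is a local count of edges joining double points, in the spirit of [Sh].

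**Lemma 8.** If $M\le n-3$, then $4t_2\le f+5u$. Equivalently,
$$9\sum_{k\ge3}(k-3)(k-6)t_k\ \ge\ (n-6)(n-27)+8D+12u. \tag{8}$$

*Proof.* Call an edge *light* if both its ends are double points.

Suppose two triangles share a light edge. Let $a,b$ be the other pseudolines through its ends. Both triangles have apex $a\cap b$, so $a$ has only two vertices. Then $a\cap b$ has multiplicity $n-1$, which is excluded.

Suppose a quadrilateral has two opposite light sides that both border triangles. Let $a,b$ carry its other two sides. Again both triangles have apex $a\cap b$. Now $a$ has only three vertices, two of them double, so $a\cap b$ has multiplicity $n-2$. This is also excluded.

Give each region a charge equal to its number of double vertices minus one. The total charge is $4t_2-f$. Let each triangle send one unit across each of its light sides. Then:

- a triangle receives nothing and ends with charge at most $0$;
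- a quadrilateral ends with at most $3+2=5$;
- a $j$-gon with $j\ge5$ ends with at most $2j-1\le5(j-3)$.

Hence $4t_2-f\le5u$. The sum in (8) equals $n(n-1)-8I+18V-4t_2$, so (8) follows from (5). ∎

We next put Theorem 2 in polynomial form. Define
$$r(k)=(k-2)(k-3)(k-6)(k+11),$$
$$P(n)=0.02866\,n^4-1.5\,n^3+28.67\,n^2-175.8\,n+305 .$$

**Lemma 9.** Suppose $n\ge16$ and $n\ge3M-2$. With $Q=\sum_k(k^4-1)t_k$,
$$f\ \ge\ \Big(\frac{12}{\pi^2}-1\Big)n^2+n-0.001-0.171\,\frac{Q}{n^2}. \tag{9}$$
If also $D\ge0$, then
$$(n^2-37)D+(1.5n^2-102)u+46(t_4+t_5)\ \le\ P(n)+0.77\sum_{k\ge7}r(k)t_k. \tag{10}$$

*Proof.* Write $\varphi(x)=x\cot x=1-\sum_{j\ge1}c_jx^{2j}$, where $c_j=2\zeta(2j)/\pi^{2j}$. Thus $c_1=1/3$, $c_2=1/45$ and $0<c_{j+1}\le c_j/\pi^2$. Theorem 2 says
$$\sum_kt_k\big(\varphi(\theta)-\varphi(k\theta)\big)\ge\varphi(\theta).$$

For $2\le k\le M$ we have $k\theta/\pi\le3/16$. Also $k^{2j}-1\le\frac{16}{15}(k^4-1)k^{2j-4}$ for $j\ge3$. Summing a geometric series and using $1+\frac{16}{15}\cdot\frac9{247}<1.039$, we get
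$$\frac3{\theta^2}\big(\varphi(\theta)-\varphi(k\theta)\big)\le k^2-1+1.039\,\frac{\theta^2}{15}(k^4-1)\le k^2-1+\frac{0.171}{n^2}(k^4-1).$$
Moreover $3\varphi(\theta)/\theta^2\ge12n^2/\pi^2-1.001$, and $\sum(k^2-1)t_k=n^2-n+f-1$. This proves (9).

Since $4.5f=n^2+3n-D-1.5u$ and $5.5-54/\pi^2<0.02866$, inequality (9) gives
$$D+1.5u\le0.02866\,n^2-1.5\,n+0.0045+0.77\,Q/n^2 .$$
Finally, $k^4-1=85k^2-360k+395+r(k)$, so (5) gives
$$Q=\tfrac{335}9n^2-\tfrac{685}3n+395+\tfrac{430}9D+\tfrac{395}3u-60t_4-96t_5+\sum_{k\ge7}r(k)t_k .$$
Substituting and rounding the coefficients gives (10). ∎

## 4. Proof of Theorem 1

Assume $M\le n-3$, and let $p$ be a vertex of multiplicity $M$.

### Case 1: $M>2n/3$

Put $j=n-M$, so $j\ge3$ and $M\ge2j+1$. Write (H) as $\sum\eta(k)t_k\ge n$, where $\eta(k)=k-k^2/4$ for $k\le4$ and $\eta(k)=9-2k$ for $k\geq5$. In all cases $\eta(k)\ge k-k^2/4$.

A vertex other than $p$ lies on $\varepsilon\in\{0,1\}$ pseudolines through $p$ and on $b\ge1$ others. It satisfies
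$$\eta(b+\varepsilon)\ge\varepsilon b-\tfrac54\tbinom b2 .$$
Indeed, the difference is at least $\frac38(b-1)(b-2)$ if $\varepsilon=1$, and at least $\frac38b(b+1)$ if $\varepsilon=0$.

Summed over these vertices, $\sum\varepsilon b=Mj$ and $\sum\binom b2=\binom j2$. Hence
$$\sum_k\eta(k)t_k-n\ \ge\ M(j-3)+9-j-\tfrac58j(j-1)\ \ge\ \tfrac18(11j^2-43j+48)>0 .$$

### Case 2: $n/3+1\le M\le2n/3$

In the first formula of (5), count only the vertices on pseudolines through $p$. This gives
$$f\ge M(n-M+1)\ge\tfrac29n(n+3).$$
Since $I\ge3f/2$, we obtain $D\le0$.

In all remaining cases, $n\ge3M-2$.

### Case 3: $M\le5$

Here $S=t_5$.

- If $M=2$, then $D=2n(3-n)\le0$.
- If $M=3$, then $n\ge7$, and (6) gives $D\le0$.
- If $M=4$, then $n\ge10$. Adding (8) to three times (6) gives $0\ge4(n-6)(n-9)+14D$.
- If $M=5$, then $n\ge13$. Adding twice (8) to three times (6) gives $18t_5\ge(n-6)(5n-63)+22D$.

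In each case $D\le S$.

We may now assume $M\ge6$, so $n\ge16$. Suppose for a contradiction that $D\ge S+1$.

Let $S_1$ and $S_2$ be the parts of $S$ with $7\le k\le12$ and with $k\ge13$. We have
$$\frac{r(k)}{(k-6)^2}=k^2+12k+23+\frac{204}{k-6}.$$
This is at most $360$ for $7\le k\le12$. For $13\le k\le M$ it is at most $0.28(3k-2)^2\le0.28n^2$. Therefore (10) and (8) give
$$(n^2-37)D+(1.5n^2-102)u\le P(n)+278S_1+0.22n^2S_2, \tag{11}$$
$$(n-6)(n-27)+8D\le36S_1+13S_2. \tag{12}$$

### Case 4: $n\ge34$

Put $c=(n^2-315)/28$, and add $c$ times (12) to (11). Since
$$n^2-37+8c=278+36c\ge0.22n^2+13c,$$
we obtain
$$(278+36c)(D-S)\le P(n)-c(n-6)(n-27).$$
As $D-S\ge1$, this implies
$$0.19752\,n^4+9n^3-919.76\,n^2+15317.4\,n-63126\le0 .$$
But this polynomial is convex on $[34,\infty)$, and its value and derivative at $34$ both exceed $12000$. This is a contradiction.

### Case 5: $16\le n\le33$

Here $S_2=0$ and $S_1\le D-1$. If $n\le18$, then also $S_1=0$.

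Inequality (12) gives $28D\ge(n-6)(n-27)+36$, and (11) gives
$$\begin{aligned}
(n^2-37)D+(1.5n^2-102)u&\le P(n)&&(n\le18),\\
(n^2-315)D+(1.5n^2-102)u&\le P(n)-278&&(n\ge19).
\end{aligned}$$
The resulting bounds on the positive integer $D$ are as follows.

| $n$ | 16 | 17 | 18 | 19 | 20 | 21 | 22 | 23 | 24 |
|---|---|---|---|---|---|---|---|---|---|
| $\lceil P(n)\rceil$ | 566 | 627 | 691 | 762 | 843 | 939 | 1056 | 1198 | 1373 |
| lower bound | 1 | 1 | 1 | 1 | 1 | 1 | 1 | 1 | 1 |
| upper bound, $u=0$ | 2 | 2 | 2 | 10 | 6 | 5 | 4 | 4 | 4 |
| upper bound, $u\ge1$ | 1 | 1 | 1 | 0 | 0 | 0 | 0 | 1 | 1 |
| $n(n+3)\bmod 9$ | 7 | 7 | 0 | 4 | 1 | 0 | 1 | 4 | 0 |

| $n$ | 25 | 26 | 27 | 28 | 29 | 30 | 31 | 32 | 33 |
|---|---|---|---|---|---|---|---|---|---|
| $\lceil P(n)\rceil$ | 1587 | 1849 | 2166 | 2548 | 3006 | 3549 | 4189 | 4938 | 5809 |
| lower bound | 1 | 1 | 2 | 3 | 3 | 4 | 5 | 6 | 8 |
| upper bound, $u=0$ | 4 | 4 | 4 | 4 | 5 | 5 | 6 | 6 | 7 |
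| upper bound, $u\ge1$ | 1 | 1 | 2 | 2 | 2 | 3 | 3 | 4 | 5 |
| $n(n+3)\bmod 9$ | 7 | 7 | 0 | 4 | 1 | 0 | 1 | 4 | 0 |

For $n\ge28$ the table forces $u=0$. For $n\le27$ the two displayed inequalities exclude $u\ge2$. The congruence (7) then leaves only the nine triples $(n,D,u)$ listed below.

In each of them $S\le3$, so $M\le7$ and $t_5+t_7\le D-1$. Relations (6), (8) and (10) take the form
$$t_4+3t_5+6t_6+10t_7=\alpha,\qquad t_4+t_5\le2t_7+\beta,\qquad46(t_4+t_5)\le278t_7+\gamma .$$
The table gives the constants, with $\gamma$ rounded up, and all nonnegative integer solutions.

| $(n,D,u)$ | $\alpha$ | $\beta$ | $\gamma$ | $(t_4,t_5,t_6,t_7)$ |
|---|---|---|---|---|
| $(16,1,1)$ | 23 | 5 | 65 | none |
| $(17,1,1)$ | 27 | 5 | 43 | none |
| $(19,4,0)$ | 36 | 4 | −534 | $(6,0,0,3)$, $(0,0,1,3)$ |
| $(20,1,0)$ | 40 | 5 | 480 | $(4,0,6,0)$ |
| $(22,1,0)$ | 51 | 4 | 609 | $(3,0,8,0)$ |
| $(23,4,0)$ | 58 | 2 | −770 | none |
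| $(25,1,1)$ | 71 | 1 | 164 | none |
| $(26,1,1)$ | 78 | 0 | 298 | $(0,0,13,0)$ |
| $(28,4,0)$ | 93 | −3 | −440 | $(1,0,12,2)$, $(3,0,10,3)$ |

**The case $n=19$.** At least $18$ pseudolines pass through one of the three $7$-fold points. Any other vertex lies on at most three of these, so $t_6=0$ and $t_4=6$.

A $4$-fold vertex needs a pseudoline $\ell$ missing all three points. This forces the three points to be joined in pairs by three distinct pseudolines, and $\ell$ is unique. Every $4$-fold vertex lies on $\ell$ and on one of the five non-joining pseudolines through the first $7$-fold point. Thus $t_4\le5$, a contradiction.

**The other cases.** Let $R$ be the set of vertices of multiplicity at least $6$. Put $s=|R|$, let $\rho_e$ be the number of points of $R$ on the pseudoline $e$, and put $J=\sum_e\rho_e$. The five remaining solutions have
$$(n,s,J)=(20,6,36),\ (22,8,48),\ (26,13,78),\ (28,14,86),\ (28,13,81).$$

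Counting pairs gives $\sum_e\binom{\rho_e}2\le\binom s2$. In the first case, $\binom\rho2\ge\rho-1$ gives $16\le15$. In the second, $\binom\rho2\ge2\rho-3$ gives $30\le28$. Both are false.

For the last three we use the theorem of Kelly and Rottenberg [KR]: an arrangement of $s$ pseudolines that is not a pencil has at least $3s/7$ double points.

By Levi's enlargement lemma [BLSWZ, §6.3], we may add pseudolines until every pair of points of $R$ is joined. The set $R$ does not lie on one pseudoline, since that would give $J\le n-1+s$. Apply the Kelly–Rottenberg theorem to the dual arrangement of this configuration, which exists by [Go]. It shows that at least $3s/7$ pairs of points of $R$ lie on a pseudoline containing no third point of $R$. Hence
$$3(J-2n)=\sum_e3(\rho_e-2)\le\sum_{\rho_e\ge3}\binom{\rho_e}2\le\binom s2-\frac{3s}7 .$$
The left side is $78$, $90$, $75$ in the three cases. The right side is less than $73$, $86$, $73$ respectively. This contradiction proves Theorem 1. ∎

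## 5. Proof of Theorem 3

**Part 1.** We must show $D\le n^2/16$. If $M\ge n/3+1$, the argument of Case 2 gives $D\le0$. Otherwise $n\ge3M-2$. If $M\le5$, the argument of Case 3 gives $D\le t_5\le n^2/20$.

So assume $M\ge6$ and $D\geq0$. Then $n\ge16$, and (10) applies. Put $\lambda=0.0286(n-16)(n+35)$. For $7\le k\le M$ we have $(k-6)(k+11)\le(n-16)(n+35)/9$, and hence
$$0.77\,r(k)\le3\lambda(k-2)(k-3).$$
Combining (10) with (6) gives
$$(n^2-37-2\lambda)D+(1.5n^2-102-6\lambda)u\le P(n)+\lambda(n-3)(n-6).$$
For $n\ge16$ the coefficient of $u$ is positive, and the coefficient of $D$ is at least $0.94n^2-2n$. The right side is at most
$$0.05726\,n^4-1.214\,n^3+8.28\,n^2\ \le\ \frac{n^2}{16}\,(0.94n^2-2n).$$
Thus $D\le n^2/16$.

**Part 2.** If $M\le2n/3$, divide Part 1 by $n$. Otherwise, a pseudoline missing an $M$-fold vertex has at least $M>2n/3\ge5n/16+1$ vertices.

**Part 3.** We have $Q\le2M^2\sum k(k-1)t_k\le2M^2n^2$. So (9) gives $f\ge(12/\pi^2-1)n^2-0.35M^2$ for all large $n$. The bound on $I$ follows from $I\ge3f/2$. ∎

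## References

[AM] M. Aguiar, S. Mahajan, *Topics in Hyperplane Arrangements*, AMS, 2017.

[BLSWZ] A. Björner, M. Las Vergnas, B. Sturmfels, N. White, G. Ziegler, *Oriented Matroids*, 2nd ed., Cambridge University Press, 1999.

[BMP] P. Brass, W. Moser, J. Pach, *Research Problems in Discrete Geometry*, Springer, 2005.

[dB] M. de Borbon, Point-balanced arrangements in the real projective plane and the Hirzebruch property, arXiv:2610.09826.

[dBP1] M. de Borbon, D. Panov, A Miyaoka–Yau inequality for hyperplane arrangements in $\mathbb{CP}^n$, arXiv:2411.09573.

[dBP2] M. de Borbon, D. Panov, The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections, arXiv:2601.15430.

[Du] A. Dumitrescu, The Dirac–Goodman–Pollack conjecture, arXiv:2204.06101.

[Go] J. E. Goodman, Proof of a conjecture of Burr, Grünbaum, and Sloane, *Discrete Math.* 32 (1980), 27–35.

[Ha] Z. Han, A note on the weak Dirac conjecture, *Electron. J. Combin.* 24 (2017), P1.63.

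[Hi] F. Hirzebruch, Singularities of algebraic surfaces and characteristic numbers, *Contemp. Math.* 58 (1986), 141–155.

[KL] J. Koizumi, Y. Liu, Magnitude homology of real hyperplane arrangements, arXiv:2604.03718.

[Ko] J. Koizumi, Magnitude and motivic zeta functions of matroids, arXiv:2609.07977.

[KR] L. M. Kelly, R. Rottenberg, Simple points in pseudoline arrangements, *Pacific J. Math.* 40 (1972), 617–622.

[La] A. Langer, Logarithmic orbifold Euler numbers of surfaces with applications, *Proc. London Math. Soc.* 86 (2003), 358–396.

[LPS] B. Lund, G. Purdy, J. Smith, A pseudoline counterexample to the strong Dirac conjecture, arXiv:1202.3110.

[Po] P. Pokora, Hirzebruch-type inequalities viewed as tools in combinatorics, *Electron. J. Combin.* 28 (2021), P1.9.

[Sh] I. N. Shnurnikov, A $t_k$ inequality for arrangements of pseudolines, *Discrete Comput. Geom.* 55 (2016), 284–295.
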